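\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\sms}{\mathrm{ss}}
\newcommand{\el}{\mathrm{el}}
\newcommand{\nel}{\mathrm{ne}}

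\title{Topological rigidity of linear actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an irreducible real representation of an arbitrary group is determined by its topological conjugacy class, provided it is not virtually a sum of conformal representations. More generally, we solve the nonlinear similarity problem for all completely reducible representations, up to passing to a subgroup of finite index. As an application, we obtain a topological invariance theorem for the linear part of a group of $C^{1+\alpha}$ germs.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Ga$ be a group, and let $\rho_i:\Ga\to\GL(V_i)$, $i=1,2$, be representations on finite dimensional real vector spaces. They are \emph{topologically equivalent}, written $V_1\sim V_2$, if there is a homeomorphism $f:V_1\to V_2$ with
$$f\circ\rho_1(\ga)=\rho_2(\ga)\circ f\quad\text{for all }\ga\in\Ga .$$
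The nonlinear similarity problem asks how far this relation is from linear isomorphism. It goes back to de Rham's work on rotations in the 1930s (see \cite{OS}), and has been studied mainly in two settings.
\begin{itemize}
\item \emph{Compact groups.} The two relations agree for compact connected Lie groups (see \cite{LW}, \cite{Sc}) and for groups of odd order (\cite{HsP}, \cite{MR}). Cappell and Shaneson \cite{CS} discovered that they differ for some finite cyclic groups; see also \cite{HaP}.
\item \emph{The groups $\Z$, $\R$ and $\R^2$} (\cite{KR}, \cite{Ku}, \cite{La}). Here there is much flexibility. For instance, all matrices near a hyperbolic matrix are topologically conjugate to it.
\end{itemize}
Much less is known when the image is not amenable, as happens for the group generated by a generic pair of matrices. In this article we treat arbitrary groups, and show that for completely reducible representations the two kinds of flexibility above are the only ones.

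A representation is \emph{conformal} if the group acts by similarities of some inner product. We call it \emph{elementary} if its restriction to some subgroup of finite index is a direct sum of conformal representations. An irreducible representation is non-elementary exactly when the identity component of its Zariski closure has a non-compact simple factor. We first state our result in this case.

\begin{theorem}[Topological rigidity I]\label{t1}
Suppose that $V_1$ is irreducible and non-elementary. Then every representation of $\Ga$ which is topologically equivalent to $V_1$ is isomorphic to $V_1$.
\end{theorem}

The image of $\Ga$ need not be discrete or finitely generated, and $f$ is only assumed to be a homeomorphism. The theorem applies, for example, whenever the Zariski closure of $\rho_1(\Ga)<\GL_d(\R)$ contains $\SL_d(\R)$ and $d\ge2$. Thus a generic pair of invertible matrices is determined up to simultaneous linear conjugacy by the topological dynamics it generates.

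\begin{Rmk}
\begin{enumerate}
\item Among unbounded irreducible representations, the conclusion of Theorem \ref{t1} characterizes the non-elementary ones; see Remark \ref{sharp}.
\item The map $f$ itself may be far from linear. A Schottky subgroup of $\SL_2(\R)$ acts properly discontinuously on an open cone in $\R^2$, and $f$ can be modified at will on a small disc in that cone and then on its translates.
\end{enumerate}
\end{Rmk}

For a general representation $V$, let $V^{\sms}$ be the direct sum of its composition factors. Write $V^{\sms}=V^{\el}\oplus V^{\nel}$, where $V^{\el}$ is the sum of the elementary factors and $V^{\nel}$ is the sum of the others.

\begin{theorem}[Topological rigidity II]\label{t2}
Let $V_1,V_2$ be arbitrary representations of $\Ga$. If $V_1\sim V_2$, then
$$V_1^{\nel}\cong V_2^{\nel}\qquad\text{and}\qquad V_1^{\el}\sim V_2^{\el}.$$
In particular, $V_1^{\sms}\sim V_2^{\sms}$.
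\end{theorem}

\begin{Rmk}
The passage to composition factors cannot be avoided. Proposition \ref{exam} exhibits a non-split extension which is topologically equivalent to the split one.
\end{Rmk}

Theorem \ref{t2} leads to a complete classification up to finite index. If $k$ is an orthogonal representation, $\chi$ a homomorphism to $\R$, and $X$ a matrix commuting with $k$, we write $ke^{\chi X}$ for the representation $\ga\mapsto k(\ga)e^{\chi(\ga)X}$.

\begin{theorem}[Classification]\label{t3}
Let $\rho_1,\rho_2$ be completely reducible representations of $\Ga$. The following are equivalent.
\begin{enumerate}
\item They are topologically equivalent on some subgroup of finite index.
\item On some subgroup of finite index,
$$\rho_i\cong\sigma\oplus\bigoplus_{j=1}^{m}k_je^{\chi_jX_{i,j}}\qquad(i=1,2),$$
where the representation $\sigma$, the orthogonal representations $k_j$ and the real-valued homomorphisms $\chi_j$ do not depend on $i$, and each $X_{i,j}$ commutes with $k_j$ and has only eigenvalues with positive real part.
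\end{enumerate}
\end{theorem}

Passing to finite index removes the examples of Cappell and Shaneson; we prove nothing new about finite groups. In the following situation no such passage is needed.

\begin{cor}\label{c1}
Suppose that the Zariski closure of $\rho_1(\Ga)$ is semisimple and Zariski connected, and that $V_2$ is completely reducible. Then $V_1\sim V_2$ if and only if $V_1\cong V_2$.
\end{cor}

Theorem \ref{t1} also has a consequence for nonlinear actions. For $0<\alpha\le1$, let $\Diff^{1+\alpha}(\R^d,0)$ be the group of germs of diffeomorphisms which fix $0$ and have $\alpha$-H\"older derivative.

\begin{theorem}[Invariance of the linear part]\label{t4}
Let $\varphi_1,\varphi_2:\Ga\to\Diff^{1+\alpha}(\R^d,0)$ be homomorphisms which are conjugate by a germ of homeomorphism of $(\R^d,0)$. Suppose that their linear parts $\rho_i(\ga)=D\varphi_i(\ga)(0)$ are irreducible, and that $\rho_1$ is non-elementary. Then $\rho_1\cong\rho_2$.
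\end{theorem}

In particular, suppose that a homeomorphism between two $C^2$ foliations matches two leaves with irreducible linear holonomy. If one of the two linear holonomy representations is non-elementary, then they are isomorphic.

\begin{Rmk}
\begin{enumerate}
\item The closest precursor of Theorem \ref{t1} that we know is Marcus's topological rigidity theorem for horocycle flows \cite{Ma}. These flows are dual to the linear actions on $\R^2$ of cocompact lattices of $\SL_2(\R)$. For Zariski dense groups acting on tori and compact homogeneous spaces, conjugacies with nearby smooth actions are studied in \cite{GHS}.
\item Theorem \ref{t4} is a non-abelian counterpart of Naishul's theorem \cite{Na}, by which the rotation angle at an elliptic fixed point is a topological invariant of holomorphic or area-preserving germs in the plane.
\end{enumerate}
\end{Rmk}

\subsection*{On the proofs}
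Call a subspace $K\subset V_1$ \emph{flat} for $f$ if $f$ carries the translates of $K$ to the translates of a subspace of $V_2$. If there are enough flat subspaces, then iterated finite differences of $f$ vanish. Hence $f$ and $f^{-1}$ are polynomial, and $Df(0)$ is an isomorphism of representations (Proposition \ref{poly}).

A given conjugacy may have no proper non-zero flat subspace, so we create some by rescaling. As in the work of Canary, Oh and Zimmer on bi-Lipschitz boundary maps \cite{COZ}, we use the self-joining $\rho_1\oplus\rho_2$ and follow the powers of one element $\ga$ in both actions. Since $f$ has no regularity, the two rates of expansion cannot be compared directly. Instead, we magnify each space according to its own rates. Equivariance forces the magnified copies of $f$ to subconverge to a homeomorphism, and the directions which $\ga^n$ expands too slowly become flat for the limit (Proposition \ref{resc}). The limit representations have the same characters as the original ones, which allows an induction on the dimension.

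Magnifying a conjugacy is a familiar device in Mostow-type rigidity, where it is done at a point of differentiability \cite{Tu}. The finite difference argument is a variant of Fr\'echet's characterization of polynomials; see \cite{AS} for related results on maps preserving families of parallel lines.

\section{Preliminaries}

All representations are real and finite dimensional, and $\Ga$ carries no topology. We often write $\ga v$ for $\rho(\ga)v$. A subset of $\Ga$ is \emph{bounded on $V$} if its image in $\End(V)$ is bounded. A \emph{conjugacy} is an equivariant homeomorphism $f:V_1\to V_2$ with $f(0)=0$. The last condition is harmless, as $f(0)$ is a fixed vector and can be subtracted. By invariance of domain, $\dim V_1=\dim V_2$.

We use the following standard facts.
\begin{enumerate}
\item[(F1)] The character of $V$ determines $V^{\sms}$.
\item[(F2)] Complete reducibility passes to normal subgroups (Clifford), and can be tested on a subgroup of finite index (Maschke). Consequently, induction from a subgroup of finite index commutes with $V\mapsto V^{\sms}$. It also preserves $\sim$: view $\Ind V$ as a space of equivariant maps $\Ga\to V$, and compose them with the conjugacy.
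\item[(F3)] A completely reducible representation with bounded character is bounded, because the trace form is non-degenerate on the algebra spanned by its image.
\end{enumerate}

Let $G$ be the Zariski closure of $\rho(\Ga)$ in $\GL(V)$, and $G^\circ$ its identity component in the Hausdorff topology. A normal subgroup $\Ga_0<\Ga$ of finite index is \emph{adapted} to $V$ if $\rho(\Ga_0)\subset G^\circ$. Such subgroups exist since $G/G^\circ$ is finite. The set $\rho(\Ga_0)$ is then irreducible in the Zariski topology, and its Zariski closure contains $G^\circ$. A subgroup adapted to $V_1\oplus V_2$ is adapted to each $V_i$. We put $\Ga_0'=[\Ga_0,\Ga_0]$.

\begin{lem}\label{str}
Suppose that $\Ga_0$ is adapted to $V$ and that $\Ga_0'$ is bounded on $V$. Then $[G^\circ,G^\circ]$ is compact, and
$$\rho(\ga)=k(\ga)e^{X(\ga)}\qquad(\ga\in\Ga_0),$$
where $k$ is a bounded representation and $X:\Ga_0\to(\End(V),+)$ is a homomorphism. Moreover:
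\begin{enumerate}
\item each $X(\ga)$ has real spectrum and commutes with $k(\Ga_0)$ and $X(\Ga_0)$;
\item $X(g\ga g^{-1})=\rho(g)X(\ga)\rho(g)^{-1}$ for all $g\in\Ga$;
\item $X(\ga)$ acts by a scalar on each irreducible $\Ga_0$-subquotient of $V$, and all composition factors of $V$ under $\Ga$ are elementary.
\end{enumerate}
\end{lem}

\begin{proof}
The group $\Ga_0'$ preserves an inner product. By Zariski density, so does $[x,y]$ for all $x,y\in G^\circ$. Since $xyx^{-1}=[x,y]y$, the action of $G^\circ$ by conjugation on its linear span has bounded orbits. This span contains the Lie algebra $\mathfrak g$. Therefore $\mathfrak g$ has an invariant inner product, $\mathfrak g=\mathfrak z\oplus[\mathfrak g,\mathfrak g]$ where $\mathfrak z$ is the center, and $[G^\circ,G^\circ]$ is compact and semisimple.

The group $\exp\mathfrak z$ is the identity component of a commutative real algebraic group. By the real Jordan decomposition, it is the product of a compact torus and $\exp\mathfrak s$, where $\mathfrak s$ consists of the elements of $\mathfrak z$ with real spectrum. Hence $G^\circ=L\times\exp\mathfrak s$, where $L$ is the unique maximal compact subgroup. Both factors are normalized by $G$. The two projections define $k$ and $X$, and (1) and (2) follow.

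Every $\Ga_0$-invariant subspace is $G^\circ$-invariant. On an irreducible $\Ga_0$-subquotient, $X(\ga)$ commutes with $\Ga_0$ and has a real eigenvalue, so it is a scalar. Such a subquotient is therefore conformal, and (3) follows from (F2).
\end{proof}

Conversely, if $V$ is elementary, then $\Ga_0'$ is bounded on $V$ for all sufficiently small adapted $\Ga_0$. This justifies the description of non-elementary irreducible representations in the introduction.

In the situation of Lemma \ref{str}, let $V(\chi)$, for $\chi\in\Hom(\Ga_0,\R)$, be the largest subspace on which all the $X(\ga)-\chi(\ga)$ are nilpotent. We call $\chi$ a \emph{weight} if $V(\chi)\ne0$. Then $V=\bigoplus_\chi V(\chi)$, and $\Ga$ permutes the summands according to its action on $\Hom(\Ga_0,\R)$ by conjugation. On the intersection of $V(\chi)$ with a completely reducible subrepresentation, $\Ga_0$ acts by $ke^\chi$. For a \emph{ray} $r=\R_{>0}\chi$, where $\chi\ne0$, set
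$$V[r]=\bigoplus_{\psi\in r}V(\psi).$$

\begin{lem}\label{ray}
Let $f:V_1\to V_2$ be a conjugacy. Suppose that $\Ga_0$ is adapted to $V_1\oplus V_2$ and that $\Ga_0'$ is bounded on it. Then $f(V_1[r])=V_2[r]$ for every ray $r$.
\end{lem}

\begin{proof}
For $\ga\in\Ga_0$, the space $S_i(\ga)=\{v\in V_i:\ga^nv\to0\text{ as }n\to\infty\}$ is the sum of the $V_i(\psi)$ with $\psi(\ga)<0$. Clearly $f(S_1(\ga))=S_2(\ga)$.

Let $\chi\in r$ and $\psi\notin r$. There is $\ga\in\Ga_0$ with $\chi(\ga)<0\le\psi(\ga)$. This is clear if $\psi$ is a non-positive multiple of $\chi$. Otherwise the image of $(\chi,\psi)$ contains a lattice of $\R^2$, and so meets each open quadrant. It follows that $V_i[r]=\bigcap_{\chi(\ga)<0}S_i(\ga)$.
\end{proof}

The next two lemmas are classical (cf.\ \cite{KR} for the first, and \cite{LW}, \cite{Sc} for the second). We include the short proofs.

\begin{lem}\label{rad}
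Let $k$ be a bounded representation of $\Ga$ on $V$, and let $\chi\in\Hom(\Ga,\R)$. If $X$ commutes with $k(\Ga)$ and all its eigenvalues have positive real part, then $ke^{\chi X}\sim ke^{\chi}$.
\end{lem}

\begin{proof}
Starting from a $k$-invariant norm, define another one by $N(v)=\int_{-\infty}^0|e^{tX}v|\,dt$. For $v\ne0$, the function $t\mapsto N(e^{tX}v)$ increases strictly from $0$ to $\infty$. The map $e^tv\mapsto e^{tX}v$, where $N(v)=1$ and $t\in\R$, extends by $0\mapsto0$ to the required conjugacy.
\end{proof}

\begin{lem}\label{cpt}
Topologically equivalent continuous representations of a compact connected Lie group are isomorphic.
\end{lem}

\begin{proof}
Characters are determined on a maximal torus $T$. A real irreducible representation of $T$ is determined by its kernel. For each closed subgroup $H<T$, the fixed spaces $V_1^H$ and $V_2^H$ are homeomorphic, so they have the same dimension. Descending induction on the finite set of kernels that occur shows that all multiplicities agree.
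\end{proof}

\section{Flat subspaces and rescaling limits}

Throughout this section, $f:V_1\to V_2$ is a conjugacy.

\begin{definition}
A linear subspace $K\subset V_1$ is \emph{flat} for $f$ if $f(K)$ is a linear subspace and $f(v+K)=f(v)+f(K)$ for all $v\in V_1$.
\end{definition}

If $K$ and $L$ are flat, so are $\ga K$, $K\cap L$ and $K+L$, with images $\ga f(K)$, $f(K)\cap f(L)$ and $f(K)+f(L)$. For the sum, note that
$$f(v+L+K)=f(v+L)+f(K)=f(v)+f(L)+f(K).$$
Also, $f(K)$ is flat for $f^{-1}$. If $K\subset L$ are flat, then $f$ induces a homeomorphism $L/K\to f(L)/f(K)$.

Put $\Delta_vf(x)=f(x+v)-f(x)$. If $v$ lies in a flat subspace $K$, then $\Delta_vf$ takes values in $f(K)$. The operators $\Delta_v$ commute, so for flat subspaces $K_1,\dots,K_m$ we get
\begin{equation}\label{diff}
K_1\cap\dots\cap K_m=0\quad\Longrightarrow\quad\Delta_{v_1}\cdots\Delta_{v_m}f=0\ \text{ for all }v_j\in K_j .
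\end{equation}
The case $m=2$, evaluated at $0$ and iterated, shows that
\begin{equation}\label{add}
f(w_1+\dots+w_l)=f(w_1)+\dots+f(w_l)\qquad(w_j\in W_j)
\end{equation}
whenever $W_1,\dots,W_l$ are flat subspaces whose sum is direct.

\begin{lem}\label{web}
Suppose that $\rho_1(\Ga)$ is Zariski irreducible, and that some flat subspace $K$ satisfies $\bigcap_{\ga\in\Ga}\ga K=0$ and $\sum_{\ga\in\Ga}\ga K=V_1$. Then $f$ is a polynomial map.
\end{lem}

\begin{proof}
For some $m$, the set
$$\Omega=\{(g_1,\dots,g_m)\in\rho_1(\Ga)^m:g_1K\cap\dots\cap g_mK=0\}$$
is non-empty. It is Zariski open in the irreducible set $\rho_1(\Ga)^m$, hence Zariski dense in it. Let $u$ be the convolution of $f$ with a smooth compactly supported function. Then $u$ also satisfies \eqref{diff}. Letting the increments tend to zero, we obtain
$$D^mu(x)(g_1v_1,\dots,g_mv_m)=0$$
for all $x\in V_1$, $v_j\in K$ and $(g_j)\in\Omega$. By density this holds for all $(g_j)\in\rho_1(\Ga)^m$. The subspaces $\ga K$ span $V_1$, so $D^mu=0$. Thus $f$ is a locally uniform limit of polynomial maps of degree less than $m$, and is itself such a map.
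\end{proof}

\begin{prop}\label{poly}
Let $\Ga_0<\Ga$ be a normal subgroup such that $\rho_1(\Ga_0)$ and $\rho_2(\Ga_0)$ are Zariski irreducible. Suppose that
\begin{enumerate}
\item the only $\Ga$-invariant flat subspaces are $0$ and $V_1$;
\item some flat subspace $K$ is not $\Ga_0$-invariant.
\end{enumerate}
Then $f$ and $f^{-1}$ are polynomial, and $V_1\cong V_2$.
\end{prop}

\begin{proof}
Let $\mathcal L$ be the set of $\Ga_0$-invariant flat subspaces. It is closed under sums, intersections and the action of $\Ga$. Let $W$ be any minimal non-zero member of $\mathcal L$. The subspaces $\ga W$ are minimal too, and they span $V_1$ by (1). Given $L\in\mathcal L$, each $\ga W$ either lies in $L$ or meets it trivially. Adding them one at a time, we find $\ga_1,\dots,\ga_l\in\Ga$ with
\begin{equation}\label{compl}
V_1=L\oplus\ga_1W\oplus\dots\oplus\ga_lW.
\end{equation}
In particular, each member of $\mathcal L$ has a complement in $\mathcal L$.

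The subspaces $K^-=\bigcap_{\ga\in\Ga_0}\ga K$ and $K^+=\sum_{\ga\in\Ga_0}\ga K$ belong to $\mathcal L$, and they are distinct by (2). Consider the induced $\Ga_0$-conjugacy
$$\bar f:K^+/K^-\to f(K^+)/f(K^-).$$
The image of $\Ga_0$ in each of these subquotients is Zariski irreducible. Lemma \ref{web}, applied with the flat subspaces $K/K^-$ and $f(K)/f(K^-)$, shows that $\bar f$ and $\bar f^{-1}$ are polynomial.

Intersecting $K^+$ with a complement of $K^-$ in $\mathcal L$, we get a non-zero $P\in\mathcal L$ with $K^+=K^-\oplus P$. Then $f(K^+)=f(K^-)\oplus f(P)$, and the quotient maps identify $f|_P$ with $\bar f$. Now choose the minimal member $W$ inside $P$. The restriction of $f$ to $W$, and hence to every $\ga W$, is polynomial with polynomial inverse. By \eqref{compl} with $L=0$ and by \eqref{add}, $f$ is a direct product of such restrictions. So $f$ and $f^{-1}$ are polynomial. The derivative $Df(0)$ is then invertible and intertwines $\rho_1$ and $\rho_2$.
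\end{proof}

We next construct flat subspaces. Let $\mathcal A\subset\End(V_1)\oplus\End(V_2)$ be the algebra spanned by the self-joining $(\rho_1\oplus\rho_2)(\Ga)$. Fix a finite set $B\subset\Ga$, containing the identity, whose image spans $\mathcal A$. Fix inner products on $V_1$ and $V_2$. Given a sequence $\ga_n\in\Ga$, define positive definite symmetric operators $T_{i,n}$ on $V_i$ by
\begin{equation}\label{T}
|T_{i,n}v|^2=|v|^2+\sum_{b\in B}|\ga_nbv|^2 .
\end{equation}

\begin{prop}\label{resc}
Along a subsequence, the limits
$$\hat\rho_i(g)=\lim T_{i,n}\rho_i(g)T_{i,n}^{-1},\qquad p_i=\lim T_{i,n}^{-1},\qquad q_i=\lim\rho_i(\ga_n)T_{i,n}^{-1}$$
exist for $i=1,2$ and all $g\in\Ga$, and the following hold.
\begin{enumerate}
\item $\hat\rho_i$ is a representation with the same character as $\rho_i$. If $\Ga_0$ is adapted to $V_1\oplus V_2$, then $\hat\rho_i(\Ga_0)$ is Zariski irreducible.
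\item The maps $f_n=T_{2,n}\circ f\circ T_{1,n}^{-1}$ converge locally uniformly to a conjugacy $\hat f$ from $\hat\rho_1$ to $\hat\rho_2$.
\item $\ker p_1$ and $\ker q_1$ are flat for $\hat f$, with images $\ker p_2$ and $\ker q_2$. Moreover, $\ker p_i$ is $\hat\rho_i(\Ga)$-invariant.
\end{enumerate}
\end{prop}

We call these data a \emph{rescaling limit} of $f$ along $(\ga_n)$.

\begin{proof}
Let $a\in\mathcal A$. For $b\in B$, the product $ba$ is a linear combination of elements of $B$ in $\mathcal A$. Hence $|T_{i,n}av|\le C_a|T_{i,n}v|$ with $C_a$ independent of $n$. Since $\mathcal A$ is finite dimensional, the linear maps
$$\mathcal A\to\End(V_i),\qquad a\mapsto T_{i,n}aT_{i,n}^{-1},$$
converge along a subsequence. The limit is a unital algebra homomorphism which preserves the trace on $V_i$. A linear image of a Zariski irreducible set is irreducible, so (1) follows.

Put $m=1+\#B$ and define $J_{i,n}:V_i\to V_i^m$ by
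$$J_{i,n}v=\bigl(T_{i,n}^{-1}v,\ (\ga_nb\,T_{i,n}^{-1}v)_{b\in B}\bigr).$$
By \eqref{T}, these are linear isometric embeddings. Along a further subsequence they converge to isometric embeddings $J_i$, and $p_i,q_i$ are two of the components of $J_i$. Let $F=f\times\dots\times f:V_1^m\to V_2^m$. The equivariance of $f$ gives
\begin{equation}\label{FJ}
F\circ J_{1,n}=J_{2,n}\circ f_n .
\end{equation}
Therefore $f_n=J_{2,n}^*\circ F\circ J_{1,n}$ converges locally uniformly to $\hat f=J_2^*\circ F\circ J_1$. In the same way $f_n^{-1}$ converges locally uniformly, so $\hat f$ is a homeomorphism. It fixes $0$, and equivariance passes to the limit. This proves (2).

In the limit, \eqref{FJ} gives $f\circ p_1=p_2\circ\hat f$ and $f\circ q_1=q_2\circ\hat f$. Since $f$ is injective, $v-w\in\ker p_1$ if and only if $\hat f(v)-\hat f(w)\in\ker p_2$, and likewise for $q_1,q_2$. Finally, $p_i\hat\rho_i(g)=\rho_i(g)p_i$. This proves (3).
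\end{proof}

\section{Topological rigidity of linear actions}

The following proposition describes the representations for which rescaling gives no useful flat subspace.

\begin{prop}\label{term}
Let $f:V_1\to V_2$ be a conjugacy, and let $\Ga_0$ be adapted to $V_1\oplus V_2$. Suppose that in every rescaling limit of $f$, the subspace $\ker p_1$ is $0$ or $V_1$, and $\ker q_1$ is $\hat\rho_1(\Ga_0)$-invariant. Then for $i=1,2$:
\begin{enumerate}
\item a subset of $\Ga$ which is bounded on some non-zero subrepresentation of $V_i$ is bounded on $V_i$;
\item $\Ga_0'$ is bounded on $V_i$;
\item if all weights of $V_i$ lie on one ray, then $V_i\sim V_i^{\sms}$.
\end{enumerate}
\end{prop}

\begin{proof}
By Proposition \ref{resc}, the hypothesis also holds for $p_2$ and $q_2$. So we fix $i$ and drop it from the notation.

(1) Suppose that $(\ga_n)$ is bounded on a subrepresentation $U\ne0$, while $\|\rho(\ga_n)\|\to\infty$. Take a rescaling limit along $(\ga_n)$. For $0\ne u\in U$, the sequence $T_nu$ is bounded by \eqref{T}, and each of its accumulation points $w$ satisfies $pw=u$. So $p\ne0$, and hence $p$ is invertible. But then $\rho(\ga_n)=(\rho(\ga_n)T_n^{-1})T_n$ converges to $qp^{-1}$ along the subsequence, a contradiction.

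(2) Let $\ga\in\Ga_0'$ and $A=\rho(\ga)$. Suppose that the spectral radius $\la$ of $A$ is greater than $1$, and take a rescaling limit along $\ga_n=\ga^n$. We have
\begin{equation}\label{qA}
q\hat\rho(\ga)=\lim A^{n+1}T_n^{-1}=Aq .
\end{equation}
Let $P$ and $P^-$ be the spectral projections of $A$ for the eigenvalues of modulus $\la$ and of modulus less than $1$, respectively. Since $\|T_n^{-1}\|\le1$, we have $P^-q=0$. On the other hand, $\|T_n\|\le C\|A^n\|$ and $\|PA^n\|/\|A^n\|\to1$. Hence
$$\|Pq\|=\lim\|PA^nT_n^{-1}\|\ge\liminf\frac{\|PA^n\|}{\|T_n\|}>0.$$
Thus all eigenvalues of $A$ on the invariant subspace $\im q$ have modulus at least $1$, and one has modulus $\la$. So $|\det(A|_{\im q})|>1$. By \eqref{qA}, this determinant is that of $\hat\rho(\ga)$ on $V/\ker q$. But $V/\ker q$ is a representation of $\Ga_0$, on which elements of $\Ga_0'$ have determinant $1$. This is a contradiction.

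Now let $U$ be an irreducible subrepresentation of $V$. We have shown that the character of $\Ga_0'$ on $U$ is bounded. Since $\Ga_0'$ is normal in $\Ga$, it is bounded on $U$ by (F2) and (F3). By (1), it is bounded on $V$.

(3) Lemma \ref{str} applies by (2). Put $\chi=\log|\det\rho|\in\Hom(\Ga,\R)$. Every weight is a positive multiple of $\chi|_{\Ga_0}$. Choose $\delta\in\Ga_0$ with $\chi(\delta)>0$, and set $X_0=X(\delta)/\chi(\delta)$. Its eigenvalues are positive.

We claim that $X=\chi X_0$ on $\Ga_0$. Given $\ga\in\Ga_0$, put $m_n=\lfloor n\chi(\ga)/\chi(\delta)\rfloor$ for $n\in\Z$. All weights are bounded on the set $\{\ga^n\delta^{-m_n}:n\in\Z\}$. This set is therefore bounded on an irreducible subrepresentation, and by (1) it is bounded on $V$. It follows that $\{e^{nY}:n\in\Z\}$ is bounded, where $Y=X(\ga)-\chi(\ga)X_0$. As $Y$ has real spectrum, $Y=0$.

By the claim and Lemma \ref{str}(2), $X_0$ commutes with $\rho(\Ga)$. So $k=\rho e^{-\chi X_0}$ is a representation of $\Ga$. It is bounded, because it is bounded on $\Ga_0$. Let $D$ be the semisimple part of $X_0$. Then $ke^{\chi D}$ is completely reducible and has the same character as $\rho=ke^{\chi X_0}$, so it is isomorphic to $V^{\sms}$. By Lemma \ref{rad}, both are topologically equivalent to $ke^\chi$.
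\end{proof}

\subsection*{Proof of Theorem \ref{t2}}
We argue by induction on $\dim V_1$, for all groups at once. The case of dimension zero is trivial. By (F1), the conclusion depends only on the characters of $V_1$ and $V_2$. Let $f:V_1\to V_2$ be a conjugacy, and let $\Ga_0$ be adapted to $V_1\oplus V_2$.

Consider a rescaling limit $\hat f$ of $f$. Suppose first that it has a $\hat\rho_1(\Ga)$-invariant flat subspace $K\ne0,V_1$. Then, for the actions $\hat\rho_i$,
$$K\sim\hat f(K)\qquad\text{and}\qquad V_1/K\sim V_2/\hat f(K).$$
We apply the induction hypothesis to both pairs and take direct sums. Suppose next that there is no such subspace, but that some flat subspace is not $\hat\rho_1(\Ga_0)$-invariant. Then $\hat\rho_1\cong\hat\rho_2$ by Proposition \ref{poly}. In both cases the theorem follows, as $\hat\rho_i$ and $\rho_i$ have the same character.

We may therefore assume that neither case occurs for any rescaling limit. By Proposition \ref{resc}(3), the hypothesis of Proposition \ref{term} holds. So $\Ga_0'$ is bounded on $V_1\oplus V_2$, and $V_1^{\nel}=V_2^{\nel}=0$ by Lemma \ref{str}(3). It remains to show that $V_1^{\sms}\sim V_2^{\sms}$.

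\smallskip\noindent\textbf{Case 1:} $0$ is a weight of one of the representations, say $V_1$. Then $\Ga$ is bounded on an irreducible subrepresentation of $V_1(0)$, hence on $V_1$ by Proposition \ref{term}(1). All orbits in $V_2$ are then relatively compact, so $\Ga$ is bounded on $V_2$. Both representations are completely reducible, and there is nothing to prove.

\smallskip
In the remaining cases $V_i=\bigoplus_rV_i[r]$, and $f(V_1[r])=V_2[r]$ by Lemma \ref{ray}.

\smallskip\noindent\textbf{Case 2:} only one ray occurs. Then $V_1^{\sms}\sim V_1\sim V_2\sim V_2^{\sms}$ by Proposition \ref{term}(3).

\smallskip\noindent\textbf{Case 3:} at least two rays occur. Let $\Ga_r\supset\Ga_0$ be the stabilizer of $r$ in $\Ga$. The induction hypothesis gives $V_1[r]^{\sms}\sim V_2[r]^{\sms}$ as representations of $\Ga_r$. We have
$$V_i\cong\bigoplus_r\Ind_{\Ga_r}^{\Ga}V_i[r],$$
where $r$ runs over representatives of the $\Ga$-orbits of the rays that occur. The conclusion follows from (F2). \qed

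\subsection*{Proof of Theorem \ref{t1}}
If $V_2\sim V_1$, then $V_1$ is a composition factor of $V_2$ by Theorem \ref{t2}. The dimensions agree, so $V_2\cong V_1$. \qed

\begin{Rmk}\label{sharp}
Let $V$ be irreducible, elementary and unbounded. Its weights are non-zero and form one $\Ga$-orbit, so $V$ is induced from the action on some $V(\chi)$ of the stabilizer of $\chi$. Extend $\chi$ to this stabilizer using the determinant on $V(\chi)$. The action then has the form $ke^\chi$ with $k$ bounded. By Lemma \ref{rad}, the representations $\Ind(ke^{s\chi})$, $s>0$, are all topologically equivalent to $V$. They have different sets of weights, so no two are isomorphic.
\end{Rmk}

\subsection*{Proof of Theorem \ref{t3}}
Lemma \ref{rad} shows that (2) implies (1). For the converse, we may replace $\Ga$ by a subgroup of finite index finitely many times. So assume that $V_1\sim V_2$. By Theorem \ref{t2}, we can put the non-elementary parts into $\sigma$, and assume that $f:V_1\to V_2$ is a conjugacy of elementary representations. We may also assume that Lemma \ref{str} applies to both with $\Ga_0=\Ga$.

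The space $V_i(0)$ consists of the vectors with bounded orbit, so $f(V_1(0))=V_2(0)$. Together with Lemma \ref{ray}, this lets us treat the zero weight and each ray separately. In either case,
$$\rho_i=k_ie^{\chi D_i}\qquad(i=1,2),$$
where $k_i$ is bounded, $\chi\in\Hom(\Ga,\R)$ may be zero, and $D_i$ is a positive scalar on each weight space.

Let $L$ be the closure of $(k_1,k_2)(\Ga)$. It is a compact Lie group, and after passing to finite index we may assume that it is connected. Let $C$ be the closure of $(k_1,k_2,\chi)(\Ga)$ in $L\times\R$. An element $(l_1,l_2,t)\in C$ acts on $V_i$ by $l_ie^{tD_i}$, and $f$ is $C$-equivariant by continuity. The closed subgroup $M=C\cap(L\times\{0\})$ of $L$ contains $[L,L]$, so $L/M$ is a torus.

The projection $C\to\R$ is proper, and so identifies $C/M$ with a closed subgroup of $\R$. The continuous homomorphism $C/M\to L/M$ therefore extends to $\R$. Since $M\supset[L,L]$, the extension lifts to a one-parameter subgroup $t\mapsto(e^{tY_1},e^{tY_2})$ of the center of $L$. Setting $m_i=k_ie^{-\chi Y_i}$, we obtain a homomorphism $(m_1,m_2):\Ga\to M$. Passing to finite index once more, we may assume that its image lies in $M^\circ$.

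As $f$ is $M^\circ$-equivariant, Lemma \ref{cpt} shows that the bounded representations $m_1$ and $m_2$ are isomorphic. Finally,
$$\rho_i=m_ie^{\chi(D_i+Y_i)} .$$
The operators $D_i$ and $Y_i$ commute with each other and with $m_i$, and $Y_i$ has imaginary spectrum. Hence the eigenvalues of $D_i+Y_i$ have positive real part, as required. \qed

\subsection*{Proof of Corollary \ref{c1}}
The representation $V_1$ is completely reducible. Suppose that $V_1\sim V_2$. By Theorem \ref{t2}, there is a conjugacy $f:V_1^{\el}\to V_2^{\el}$, and it suffices to show that $V_1^{\el}\cong V_2^{\el}$.

The Zariski closure $H$ of $\Ga$ in $\GL(V_1^{\el})$ is semisimple and Zariski connected. By Lemma \ref{str}, it is compact. Compact linear groups are Zariski closed, so $H$ is connected and is the ordinary closure of the image of $\Ga$. The orbits in $V_2^{\el}$ are then bounded as well. Thus the closure $C$ of $\Ga$ in $\GL(V_1^{\el})\times\GL(V_2^{\el})$ is compact. The projection $C\to H$ is onto, and it is injective because $f$ is $C$-equivariant. So $C$ is connected, and Lemma \ref{cpt} applies. \qed

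\section{Groups of germs with irreducible linear part}

In this section, $\varphi_1,\varphi_2:\Ga\to\Diff^{1+\alpha}(\R^d,0)$ are homomorphisms with irreducible linear parts $\rho_1,\rho_2$, and $h$ is a germ of homeomorphism of $(\R^d,0)$ with
$$h\circ\varphi_1(\ga)=\varphi_2(\ga)\circ h\qquad(\ga\in\Ga).$$
The neighborhood on which this identity holds may depend on $\ga$. We will obtain a conjugacy between $\rho_1$ and $\rho_2$ by magnifying $h$. Let $\mathbb B_R$ denote the closed ball of radius $R$ about $0$.

\begin{lem}\label{dist}
Let $g$ be a $C^{1+\alpha}$ map defined near $0\in\R^d$, with $g(0)=0$. Suppose that $A=Dg(0)$ has spectral radius $\la>1$, and put $a_n=\|A^n\|$. There is $C>0$ such that for all small $\e>0$, all $0\le k\le n$ and all $x\in\mathbb B_{\e/a_n}$,
$$|g^k(x)|\le C\e\qquad\text{and}\qquad\|Dg^k(x)-A^k\|\le C\e^\alpha a_k .$$
\end{lem}

\begin{proof}
There is $s\ge0$ such that $a_n$ is comparable to $(n+1)^s\la^n$. Hence
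\begin{equation}\label{an}
a_j\le C_1\la^{j-n}a_n\quad(j\le n),\qquad a_{k-1-j}\,a_j\le C_1(k-j)^sa_k\quad(j<k).
\end{equation}
Fix $n$ and $k\le n$. Suppose that for all $j<k$, the map $g^j$ is defined on $\mathbb B_{\e/a_n}$ and satisfies $\|Dg^j\|\le2a_j$ there. Then
$$|g^j(x)|\le2\e a_j/a_n\le2C_1\e\la^{j-k}\qquad(j<k).$$
In particular, $g^k$ is defined on this ball if $\e$ is small. We have
$$Dg^k(x)-A^k=\sum_{j<k}A^{k-1-j}\bigl(Dg(g^j(x))-A\bigr)Dg^j(x).$$
By \eqref{an} and the H\"older condition, the norm of this sum is at most $C_2\e^\alpha a_k\sum_{l\ge1}l^s\la^{-\alpha l}$. For $\e$ small, independently of $k$ and $n$, this is at most $a_k$. So $\|Dg^k\|\le2a_k$, and both estimates follow by induction on $k$.
\end{proof}

\begin{prop}\label{blow}
Suppose that for some $\ga\in\Ga$, both $\rho_1(\ga)$ and $\rho_2(\ga)$ have spectral radius greater than $1$. Then $\rho_1\sim\rho_2$.
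\end{prop}

\begin{proof}
Choose a finite set $B\subset\Ga$ such that $\rho_i(B)$ and $\rho_i(\Ga)$ have the same linear span for $i=1,2$. By irreducibility, $\rho_i(B)v$ spans $\R^d$ for every $v\ne0$. By compactness there is $c>0$ with
\begin{equation}\label{low}
\max_{b\in B}|u\rho_i(b)v|\ge c\|u\|\,|v|\qquad(u\in\End(\R^d),\ v\in\R^d).
\end{equation}
Fix representatives of the germs $h$, $g_i=\varphi_i(\ga)$ and $\varphi_i(b)$, $b\in B$. Put $a_{i,n}=\|\rho_i(\ga)^n\|$ and
$$\Phi_{i,n}(v)=\bigl(g_i^n\circ\varphi_i(b)(v/a_{i,n})\bigr)_{b\in B},\qquad h_n(v)=a_{2,n}\,h(v/a_{1,n}).$$
By Lemma \ref{dist}, the derivative of $\Phi_{i,n}$ on $\mathbb B_\e$ differs from the linear map $(a_{i,n}^{-1}\rho_i(\ga^nb))_{b\in B}$ by $O(\e^\alpha)$, uniformly in $n$. By \eqref{low}, there are $\e>0$ and $L\ge1$ such that all the $\Phi_{i,n}$ are $L$-bi-Lipschitz on $\mathbb B_\e$. They map $0$ to $0$.

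The first estimate of Lemma \ref{dist} lets us take $\e$ so small that the orbit segments defining $\Phi_{1,n}$ on $\mathbb B_\e$ stay in a neighborhood where the conjugacy equations for $\ga$ and for all $b\in B$ hold. With $H=h\times\dots\times h$, we then have
$$\Phi_{2,n}\circ h_n=H\circ\Phi_{1,n}\quad\text{on }\mathbb B_\e .$$
Choose $0<\delta<\e$ such that $|H(y)|<\e/L$ whenever $|y|\le L\delta$. The connected set $h_n(\mathbb B_\delta)$ contains $0$. It misses the boundary of $\mathbb B_\e$, on which $|\Phi_{2,n}|\ge\e/L$. So $h_n(\mathbb B_\delta)\subset\mathbb B_\e$, and
$$|h_n(v)-h_n(w)|\le L\,|H(\Phi_{1,n}(v))-H(\Phi_{1,n}(w))|\qquad(v,w\in\mathbb B_\delta).$$
Thus $(h_n)$ is equicontinuous on $\mathbb B_\delta$.

Given $R>0$, use \eqref{an} to choose $m$ with $Ra_{1,n-m}/a_{1,n}\le\delta$ for all $n\ge m$. We have
$$h_n(v)=\frac{a_{2,n}}{a_{2,n-m}}\,h_{n-m}\Bigl(\frac{a_{1,n-m}}{a_{1,n}}\,v\Bigr)\qquad\text{and}\qquad\frac{a_{2,n}}{a_{2,n-m}}\le a_{2,m}.$$
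So $(h_n)_{n\ge m}$ is equicontinuous on $\mathbb B_R$. By symmetry, the same holds for the inverses. All these maps fix $0$, so a subsequence of $(h_n)$ converges locally uniformly to a homeomorphism $f$ of $\R^d$.

For each $g\in\Ga$, the maps $v\mapsto a_{i,n}\varphi_i(g)(v/a_{i,n})$ converge locally uniformly to $\rho_i(g)$. On any given ball they are conjugated by $h_n$ once $n$ is large. Hence $f\circ\rho_1(g)=\rho_2(g)\circ f$.
\end{proof}

We will use two known results.
\begin{itemize}
\item (Furstenberg; see \cite[Lemma 3.2.1]{Zi}.) A probability measure on $\PP(W)$ which is invariant under an unbounded subgroup of $\SL(W)$ is supported on a union of two proper projective subspaces.
\item (\cite{BL}, \cite{Pr}.) A Zariski dense subgroup of a non-compact connected semisimple real algebraic group contains a loxodromic element, that is, one whose Jordan projection lies in the interior of the positive Weyl chamber.
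\end{itemize}

\subsection*{Proof of Theorem \ref{t4}}
Let $\Ga_0$ be adapted to $\rho_1\oplus\rho_2$. The Zariski closure of the self-joining $(\rho_1\oplus\rho_2)(\Ga_0)$ is reductive and Zariski connected. Hence the Zariski closure $S$ of $(\rho_1\oplus\rho_2)(\Ga_0')$ is semisimple and Zariski connected. By Lemma \ref{str}(3), $\rho_1(\Ga_0')$ is unbounded.

\smallskip\noindent\textbf{Claim:} $\rho_2(\Ga_0')$ is unbounded.

Suppose not, and choose a $\rho_2(\Ga_0')$-invariant inner product. Let $\mu_t$ be the normalized Lebesgue measure on its ball of radius $t$. For $\ga\in\Ga_0'$, the derivative of the $C^1$ map $\varphi_2(\ga)$ at $0$ is orthogonal. So the total variation of $\varphi_2(\ga)_*\mu_t-\mu_t$ tends to $0$ as $t\to0$.

For small $x\ne0$, let $\pi(x)\in\PP(\R^d)$ be the line through $h^{-1}(x)$. Since $\varphi_1(\ga)$ is differentiable at $0$, the distance between $\pi(\varphi_2(\ga)x)$ and $\rho_1(\ga)\pi(x)$ tends to $0$ as $x\to0$. Therefore any weak limit point $\nu$ of $\pi_*\mu_t$ as $t\to0$ is invariant under $\rho_1(\Ga_0')$.

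Let $W$ be a subspace of minimal dimension with $\nu(\PP(W))>0$. Distinct images of $\PP(W)$ under $\rho_1(\Ga_0')$ have equal measure and meet in null sets, so there are finitely many of them. As $S$ is Zariski connected and semisimple, $\rho_1(\Ga_0')$ preserves $W$ and acts on it with determinant $1$. By Furstenberg's lemma and the minimality of $W$, this action is bounded. The vectors with bounded $\rho_1(\Ga_0')$-orbit thus form a non-zero $\rho_1(\Ga)$-invariant subspace, which must be $\R^d$. This contradicts the unboundedness of $\rho_1(\Ga_0')$, and proves the claim.

\smallskip
Choose $\ga\in\Ga_0'$ whose image in $S$ is loxodromic. Both representations of $S$ on $\R^d$ are unbounded, so each has a non-zero dominant restricted weight. Such a weight is positive on the interior of the Weyl chamber. Hence $\rho_1(\ga)$ and $\rho_2(\ga)$ have spectral radius greater than $1$. Proposition \ref{blow} gives $\rho_1\sim\rho_2$, and Theorem \ref{t1} gives $\rho_1\cong\rho_2$. \qed

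\section{An example}

We finish by showing that $V_2$ must be assumed completely reducible in Corollary \ref{c1}. Let $\Ga$ be a torsion-free cocompact lattice of $G=\SL_2(\R)$, isomorphic to a surface group of genus $g\ge2$. An Euler characteristic computation gives $\dim H^1(\Ga,(\R^2)^*)=4g-4$. So there is a non-split extension
$$0\to\R\to V\xrightarrow{\ \pi\ }\R^2\to0$$
of the standard representation of $\Ga$ by the trivial one. The section constructed below parametrizes the cone over an invariant curve in $\PP(V)$, which is known from the work of Barbot \cite{Ba}.

\begin{prop}\label{exam}
The representation $V$ is topologically equivalent to $\R\oplus\R^2$, but not isomorphic to it.
\end{prop}

\begin{proof}
It suffices to find a continuous equivariant section $s:\R^2\to V$ of $\pi$, for then $(z,w)\mapsto z+s(w)$ is a conjugacy.

The group $\Ga$ acts on the affine space $\Sigma$ of linear sections of $\pi$. A partition of unity gives a continuous equivariant map $\sigma:G\to\Sigma$. For $x,y\in G$, put
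$$\beta(x,y)=(\sigma(xy)-\sigma(x))\circ x\in\Hom(\R^2,\R).$$
Since $\Ga$ acts trivially on $\ker\pi$, we have $\beta(\ga x,y)=\beta(x,y)$. By cocompactness, $\beta$ is bounded as long as $y$ stays in a compact set.

Let $a_t=\operatorname{diag}(e^t,e^{-t})$ and $s_t(x)=\sigma(xa_t)xe_1$. Uniformly for $x\in G$ and $y$ in a compact set,
\begin{equation}\label{sec}
\sigma(xa_ty)xe_1-s_t(x)=\beta(xa_t,y)a_{-t}e_1=O(e^{-t}).
\end{equation}
Taking $y=a_u$ with $0\le u\le1$, we see that $s_t$ converges uniformly as $t\to\infty$. The limit $s_\infty:G\to V$ is continuous and equivariant, and satisfies $\pi s_\infty(x)=xe_1$ and $s_\infty(xa_u)=e^us_\infty(x)$.

If $n\in G$ fixes $e_1$, then $a_{-t}na_t$ is bounded for $t\ge0$. Taking $y=a_{-t}na_t$ in \eqref{sec} gives $s_\infty(xn)=s_\infty(x)$. So $s(xe_1)=s_\infty(x)$ defines a continuous equivariant section over $\R^2\setminus\{0\}$. It is positively homogeneous of degree one, and therefore extends continuously to $0$.
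\end{proof}

\end{document}
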